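# Distributed Optimization with Coupling Constraints in Nearly $\sqrt{ND}$ Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an arbitrarily small loss in the exponent, the number of communication rounds needed for nonsmooth convex problems whose constraints couple neighboring agents. Let $N$ be the total number of shared scalar variables and $D$ the diameter of the network. Primal-dual methods reach accuracy $\varepsilon$ in $O(1/\varepsilon)$ rounds, and interior-point methods in $\tilde O(D\sqrt N\log(1/\varepsilon))$ rounds. For every $\delta>0$ and every network, we give an algorithm with messages of polynomial length that takes $\tilde O(D^{1/2+\delta}\sqrt N\log(1/\varepsilon))$ rounds. It uses a Gaussian smoothing of monotone relations that preserves monotonicity, and can therefore be nested across the distance scales of the network. We also prove that every randomized protocol needs $\min\{1/\varepsilon,\sqrt{ND}\}^{1-\delta}$ rounds up to logarithmic factors, even on trees with polylogarithmic local dimension.

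## I. Introduction

Let $\mathcal G=(\mathcal V,\mathcal E)$ be a connected undirected graph on $n\ge2$ agents with diameter $D$. Each edge $e$ carries a shared vector of dimension $d_e\ge1$, and each endpoint $i$ holds a copy $x_{i,e}$ of it. With $x_i=(x_{i,e})_{e\ni i}$, we study
$$
\text{minimize}\quad h(x)=\sum_{i\in\mathcal V}h_i(x_i)\qquad\text{subject to}\quad (Ax)_e:=x_{i,e}-x_{j,e}=0\quad\forall e=\{i,j\}\in\mathcal E. \tag{1}
$$
Each $h_i$ is a closed proper convex function known only to agent $i$. It may be nonsmooth and may take the value $+\infty$. We put $N=\sum_e d_e$, so that $D\le n-1\le N$.

### A. Motivating Examples

*1) Sparse nonlinear constraints.* Wu, Wang and Lu [1] consider constraints $\sum_j g_{ij}(z_j)\le0$ in which $j$ ranges over agent $i$ and its neighbors. Let neighbor $j$ impose $g_{ij}(z_j)\le t_{ij}$ and share $t_{ij}$ with $i$, who imposes $\sum_jt_{ij}\le0$. Minimizing out the private variables over compact local domains gives (1). Linear equalities are treated in the same way. A group of $m$ dense constraints can be carried by partial sums along a spanning tree, which adds $(n-1)m$ to $N$.

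*2) Chains of subsystems.* For $n$ subsystems in series, with state dimension $d$, we have $D=n-1$ and $N=(n-1)d$. Our bound is $\tilde O(n^{1+\delta}\sqrt d\log(1/\varepsilon))$, in place of $\tilde O(n^{3/2}\sqrt d\log(1/\varepsilon))$.

*3) Grids.* On a square grid with polylogarithmic edge dimensions, the factor multiplying $\log(1/\varepsilon)$ drops from about $n$ to $n^{3/4+\delta}$.

### B. Literature Review

The IPLUX algorithm [1] and the primal-dual method of [2] converge at rate $O(1/k)$. Recent work obtains $o(1/k)$ with inexact steps [3] and allows time-varying digraphs [4]. Optimal first-order methods for affine coupling appear in [5], [6]. Without further regularity, these methods need a number of rounds polynomial in $1/\varepsilon$.

Path-following with the universal barrier [7] solves (1) in $O(\sqrt N\log(N/\varepsilon))$ iterations. Each iteration solves a global linear system, which takes $O(D)$ rounds. Distributed interior-point methods [8], [9] likewise traverse the network in every iteration. Hierarchical and multi-timescale splitting methods [10], [11] reduce the use of expensive links, but they are first-order methods. We know of no earlier bound for (1) that has a factor $\sqrt N\log(1/\varepsilon)$ and is sublinear in $D$.

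The lower bounds in [5], [12] restrict how agents form their iterates. The bound in [13] concerns a parallel oracle in high dimension.

Several of our ingredients are classical:

- Minty's parametrization of monotone relations [14].
- Randomized smoothing [15] and the averaging of resolvents [16].
- Hierarchical ball growing [19].
- Pointer chasing [20].

Our matching condition is a matrix version of the divergence-free condition in vector approximate message passing [17]. That method is known to be an adaptive form of Peaceman–Rachford splitting [18].

### C. Contributions and Paper Organization

1. Our main result, Theorem 1, lowers the exponent of the diameter from $1$ to $1/2+\delta$ on every network. It assumes no smoothness, strong convexity or error bound.
2. The method rests on a smoothing operation that turns a monotone relation into another monotone relation. A smoothed cluster of agents can thus serve as a single agent at the next distance scale. Nesting exact solvers would multiply their iteration counts, whereas here the counts telescope.
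3. Theorem 2 shows that the bound is nearly optimal among all protocols.

These are results about rounds. Local computation is unrestricted, and the message length is a polynomial whose degree depends on $\delta$.

Section II reformulates the problem, Section III develops the algorithm, and Section IV states the results. Section V concludes. The proofs are in the Appendix.

### D. Notation

The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the Frobenius norm of a matrix. The vector $\xi$ is standard Gaussian. For $\varepsilon\in(0,1)$ we set $L=\log_2(2N/\varepsilon)$. The notation $\tilde O$ hides powers of $\log(N+L)$.

## II. Problem Reformulation

### A. Communication Model

In each synchronous round, every agent may send $B$ bits to each neighbor. The graph, the dimensions, $\varepsilon$ and a source of randomness are public. At the end, agent $i$ outputs $x_i$.

**Assumption 1.** There are $x^\star$ and $w^\star$ of norm at most $1$ such that $Ax^\star=0$, $h^\star:=h(x^\star)<\infty$, and $h(x)+\langle w^\star,Ax\rangle\ge h^\star$ for all $x$.

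Other known bounds on these norms reduce to this case by rescaling. We call $x$ an *$\varepsilon$-solution* if $|h(x)-h^\star|\le\varepsilon$ and $\|Ax\|\le\varepsilon$.

### B. Underlying Hierarchy

Fix an integer $H\ge1$ and let $\beta=D^{1/H}$.

**Proposition 1.** There are nested partitions of $\mathcal V$ into *clusters* of levels $0,\dots,H$, with singletons at level $0$ and $\mathcal V$ at level $H$, such that:

(a) Each level-$k$ cluster induces a connected graph of diameter at most $\rho_k=(C\beta\log 2N)^k$, for an absolute constant $C$.

(b) The edges between different level-$k$ clusters have total dimension at most $N/\beta^k$.

*Proof.* See Appendix A. ∎

The *children* of a level-$k$ cluster are the level-$(k-1)$ clusters it contains.

### C. Equivalent Problem

For $y=(y_e)_{e\in\mathcal E}$, write $y_i=(y_e)_{e\ni i}$ and define
$$
f_i(y_i)=\min_{\|x_i\|\le1}\{h_i(x_i)+2\|x_i-y_i\|\},\qquad f(y)=\sum_if_i(y_i). \tag{2}
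$$

**Proposition 2.** Each $f_i$ is convex and $2$-Lipschitz, and it does not increase when a block $y_e$ is projected onto the unit ball. Moreover, $\min f=h^\star$. If $f(y)\le h^\star+\varepsilon$, then the minimizers in (2) form an $\varepsilon$-solution.

*Proof.* See Appendix A. ∎

## III. Algorithm

### A. Frames and Loads

On $Z_m=\mathbb R^m\times\mathbb R^m$, let $Q(y,\theta)=\langle y,\theta\rangle$. A relation $\mathcal A\subset Z_m$ is *monotone* if $Q(p-p')\ge0$ for all $p,p'\in\mathcal A$.

A *frame* is a linear isomorphism $F:\mathbb R^m\times\mathbb R^m\to Z_m$ with
$$Q(F(a,r))=\|a\|^2-\|r\|^2.$$
For $P\succ0$, one example is $F_P(a,r)=(P^{-1/2}(a+r),\,P^{1/2}(a-r))$. If $F$ is a frame and $S\in\mathbb R^{m\times m}$, then $F\mathsf B(S)$ is also a frame, where
$$
\mathsf B(S)=\begin{bmatrix}C_1&S^T\\ S&C_2\end{bmatrix},\qquad C_1=(I+S^TS)^{1/2},\quad C_2=(I+SS^T)^{1/2}.
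$$
Note that $\mathsf B(S)^{-1}=\mathsf B(-S)$.

In the coordinates of any frame, the maximal monotone relations are exactly the graphs of nonexpansive maps $a\mapsto r$ defined on all of $\mathbb R^m$ [14].

A *load* is a pair $(p_0,G)$ consisting of a point and a frame. The two components of $G^{-1}(p-p_0)$ are the *offset* and the *reading* of $p$. We say that $p$ is *on* the load if its offset is zero. A maximal monotone relation has exactly one point on each load. Conversely, a monotone relation with a point on every load is maximal.

### B. Smoothing a Monotone Relation

Let $\mathcal A$ be maximal monotone and $\sigma>0$. A *chart* $(z,F)$, consisting of a center and a frame, defines a nonexpansive map $R$ through
$$
z+\sigma F(\xi,R(\xi))\in\mathcal A. \tag{3}
$$
Set
$$
b=\mathbb E R(\xi),\qquad M=\mathbb E[R(\xi)\xi^T],\qquad \Phi=\big(\tfrac32\|b\|^2+\|M\|^2\big)^{1/2}.
$$
We call $\Phi$ the *residual*. The chart is *matched to $\mathcal A$ at scale $\sigma$* if $\Phi=0$. The centers of the matched charts form the smoothed relation.

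### C. Nested Relations

The algorithm consists of *runs*. A run works on one cluster $\bar K$ of some level $\bar k\ge1$ and fixes $y_e$ on the edges that join different children of $\bar K$. The variables on edges leaving $\bar K$ have already been fixed, so these edges are deleted.

The *ports* of $\bar K$ are the edges to be fixed. The ports of a lower-level cluster are the edges with exactly one endpoint in it. Each port $e$ carries a pair $(y_e,\theta_e)$. Define
$$
m_k=2N/\beta^k\quad(k<\bar k),\qquad m_{\bar k}=1,\qquad \sigma_k=\tau/\sqrt{m_k},
$$
where $\tau>0$ is a homotopy parameter. For $k<\bar k$, the ports of all level-$k$ clusters have total dimension at most $m_k$.

For a cluster $K$, let $z$ collect the port variables of its children and let $p$ collect its own. The *wiring* $\mathcal D_K$ is the subspace of pairs $(z,p)$ satisfying the following conditions:

- On an edge joining two children, their $y$-values agree and their $\theta$-values sum to zero.
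- On a port of $K$, the values of $K$ and of the incident child agree.

For $K=\bar K$, the condition on each port is instead that $y_e$ equals both children's $y$-values and $\theta_e$ equals the sum of their $\theta$-values. In every case, $Q(z)=Q(p)$ on $\mathcal D_K$, and $\mathcal D_K$ has half the ambient dimension.

Let $\lambda=\varepsilon/(4HN)$. At level $0$, put
$$\mathcal A_{i,\tau}=\{(y,\theta):\theta\in\partial f_i(y)+\lambda y\}.$$
For $K$ of level $k\ge1$, let $\mathcal B_{K,\tau}$ be the product of its children's relations, and define
$$
\mathcal A_{K,\tau}=\{p:\ (z,p)\in\mathcal D_K\text{ for some chart }(z,F)\text{ matched to }\mathcal B_{K,\tau}\text{ at scale }\sigma_{k-1}\}.
$$
For $\tau=0$ we require $z\in\mathcal B_{K,0}$ instead. Let $\mathcal L_K$ be the relation $\mathcal A_{K,0}$ obtained when all $f_i$ vanish. It is public, and it is the graph of a positive definite matrix.

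### D. Matching Step

A *state* of a level-$k$ cluster $K$ is a tuple $(\tau,z,F,p)$ with $(z,p)\in\mathcal D_K$. Its residual is that of $(z,F)$ for $\mathcal B_{K,\tau}$ at scale $\sigma=\sigma_{k-1}$.

Let $G$ be the frame of a load on $K$. Given $(\hat b,S,u)$, a *step* finds $(a,v)$ with $(F(a,\hat b),G(u,v))\in\mathcal D_K$ and updates
$$
z\leftarrow z+\sigma F(a,\hat b),\qquad p\leftarrow p+\sigma G(u,v),\qquad F\leftarrow F\mathsf B(S). \tag{4}
$$
Since $Q(z)=Q(p)$ on $\mathcal D_K$,
$$
\|a\|^2+\|v\|^2=\|\hat b\|^2+\|u\|^2. \tag{5}
$$
This identity and the dimension of $\mathcal D_K$ show that $(a,v)$ exists and is unique. The step is *exact* if $(\hat b,S)=(b,M)$.

The *initial state* for a given load is obtained as follows. Take $z=p=0$ and the block-diagonal frame $F_P$, where $P$ represents the product of the children's linear relations $\mathcal L_{K'}$. Then make one step with $\hat b=0$ and $S=0$ that puts $p$ on the load. This requires no communication.

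### E. Distributed Implementation

Let $\Gamma=N+L+\Gamma_0$, where $\Gamma_0$ is a large constant depending on $H$. Set
$$
\kappa=\lceil\ln\Gamma\rceil,\qquad \tau_0=\Gamma^{5H+2}/\sqrt\lambda,\qquad \zeta_k=\Gamma^{-5(\bar k-k)},\qquad I_k=\kappa^2\lceil\sigma_k/\sigma_{k-1}\rceil .
$$

A *tracker* for a level-$k$ cluster starts at $\tau_0$ with some load. It then receives *calls*, each consisting of a new parameter $\tau'$ and a new load, and it answers with a point on that load. A call is *admissible* if, with $\sigma_k$ evaluated at the current $\tau$,
$$
0\le\tau-\tau'\le\min\{\tau/2,\ \kappa\sigma_k\}
$$
and the previous answer has offset of norm at most $\kappa\sigma_k$ from the new load.

A level-$0$ tracker answers exactly, by local computation. A level-$k$ tracker with $k\ge1$ starts from the initial state and keeps $F$ block diagonal with respect to the children. It uses public Gaussian seeds $\xi_1,\dots,\xi_{J_k}$, drawn independently for different levels. Here $J_k$ is a power of $\Gamma$ specified in Appendix E.

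For each $j$ and each child $K'$, the tracker maintains a tracker for $K'$, called a *replica*. The load of this replica is the $K'$-block of
$$
(z+\sigma F(\xi_j,0),\ F),\qquad \sigma=\sigma_{k-1}. \tag{6}
$$
Its reading divided by $\sigma$, denoted $r_{j,K'}$, approximates the $K'$-block of $R(\xi_j)$.

**Algorithm 1 (one call to a level-$k$ tracker).** Let $o$ be the offset of $p$ from the new load. Perform $I_k+\kappa^2$ iterations of the following operations, and then return $p$.

1. Each child $K'$ averages $r_{j,K'}$ and $r_{j,K'}\xi_{j,K'}^T$ over $j$, counting discarded replicas as zero. It clips the entries to $[-1,1]$, rounds them to multiples of $\zeta_k\Gamma^{-3}$, and floods them through $K$. They form the blocks of $\hat b$ and of the block-diagonal matrix $S$.
2. Every agent in $K$ performs step (4). In the first $I_k$ iterations it uses $u=-o/(I_k\sigma)$ and then lowers $\tau$ by a fraction $1/I_k$ of the requested decrease. In the remaining iterations it uses $u=0$.
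3. All replicas are called in parallel with the new $\tau$ and the new loads (6). A replica whose call is not admissible is discarded permanently.

Only the rounded averages are transmitted. Every agent reconstructs from them the states of the trackers in which it takes part.

A run gives the tracker for $\bar K$ the load $(0,F_{\lambda I})$, which represents the equation $\theta=-\lambda y$. It halves $\tau$ in each call until
$$\tau\le\tau_{\rm end}:=\varepsilon\sqrt\lambda/\Gamma^2,$$
and fixes the ports at the $y$-component of the last answer.

The full algorithm, *nested dithered splitting* (NDS), performs runs for $\bar k=H,H-1,\dots,1$. Clusters of the same level run in parallel. Finally, each agent outputs its minimizer in (2).

## IV. Convergence Analysis

The first lemma shows that smoothing preserves monotonicity and controls its dependence on the scale.

**Lemma 1.** Let $\mathcal A,\mathcal A'\subset Z_m$ satisfy $Q(p-p')\ge-\eta$ for all $p\in\mathcal A$ and $p'\in\mathcal A'$. Suppose $\mathcal A$ is maximal monotone and $(z,F)$ is matched to it at scale $\sigma$. Then
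$$Q(z-p')\ge-\eta-m\sigma^2\qquad\forall p'\in\mathcal A'.$$
If $\mathcal A'$ is also maximal monotone and $(z',F')$ is matched to it at scale $\sigma'$, then
$$Q(z-z')\ge-\eta-m(\sigma-\sigma')^2.$$

*Proof.* See Appendix B. ∎

The second lemma shows that a step contracts the residual at a rate independent of the dimension.

**Lemma 2.** There are absolute constants $c_0\in(0,1/4)$ and $C_0$ with the following property. Suppose $\mathcal B_{K,\tau}$ is maximal monotone and $\Phi$, $\|u\|$ and $\zeta:=\|(\hat b-b,S-M)\|$ are at most $c_0$. Then the residual after step (4) satisfies
$$\Phi'\le0.9\,\Phi+C_0(\zeta+\|u\|)\qquad\text{and}\qquad \Phi'\le1.$$

*Proof.* See Appendix C. ∎

**Lemma 3.** Let $\tau>0$. For each level $k$, with $k\ge1$ in (b)–(d):

(a) Every $\mathcal A_{K,\tau}$ is maximal monotone. For any set of level-$k$ clusters and any $p_K\in\mathcal A_{K,\tau}$,
$$
\sum_KQ(p_K-p_K')\ge\begin{cases}-k(\tau-\tau')^2&\text{if }p'_K\in\mathcal A_{K,\tau'},\ \tau'\ge0,\\ -n/\lambda&\text{if }p'_K\in\mathcal L_K.\end{cases}
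$$

(b) If a state has $\Phi\le1$, lowering $\tau$ to $\tau'\ge\tau/2$ increases $\Phi$ by at most $5\sqrt k\,(\tau-\tau')/\sigma_{k-1}$.

(c) The initial state has $\Phi\le2\sqrt{n/\lambda}/\sigma_{k-1}$.

(d) If a state has $\Phi\le c_0$ and $p$ is on a load, then the reading of $p$ is within $10\sigma_{k-1}\Phi$ of the reading of the point of $\mathcal A_{K,\tau}$ on that load.

*Proof.* See Appendix D. ∎

**Lemma 4.** With probability at least $1-1/(10H)$, the following holds in all runs of level $\bar k$. As long as the calls to a level-$k$ tracker are admissible, the readings of its answers, including its initial point, are within $\zeta_k\sigma_k$ of the exact readings for $\mathcal A_{K,\tau}$.

*Proof.* See Appendix E. ∎

These lemmas give the main result.

**Theorem 1.** For every $\delta>0$ there is a constant $C$ such that the following holds on every network under Assumption 1. With $H=\lceil1/(2\delta)\rceil$, NDS returns an $\varepsilon$-solution with probability at least $9/10$. It uses messages of at most $(N+L)^C$ bits and at most
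$$
C\,D^{1/2+\delta}\sqrt N\;L\;\log_2^C(N+L)
$$
rounds.

*Proof.* See Appendix F. ∎

The converse places no restriction on what the agents compute or on the content of their messages.

**Theorem 2.** For every $\delta\in(0,1)$ there is a constant $C$ with the following property. Let $N\ge2$, $\log_2N\le D\le N$, $B\ge1$, and
$$W=\min\{1/\varepsilon,\sqrt{ND}\}.$$
There is a tree with diameter at most $D$, total edge dimension at most $N$, and $\dim x_i\le\log_2^C(2NB)$ for all $i$, on which the following holds. Any protocol with $B$-bit messages that finds an $\varepsilon$-solution with probability at least $1/2$, for all $1$-Lipschitz $h_i$ satisfying Assumption 1, needs at least
$$\big\lfloor W^{1-\delta}/\log_2^C(2NB)\big\rfloor$$
rounds.

*Proof.* See Appendix G. ∎

**Corollary 1.** Fix $c>0$ and $\delta\in(0,1)$. Let $\varepsilon\ge N^{-c}$ and $\log_2N\le D\le N$, and let $B$ be a sufficiently large fixed power of $N$. Over networks with total dimension at most $N$ and diameter at most $D$, the worst-case round complexity of (1) lies between $W^{1-\delta}$ and $W^{1+\delta}$, up to powers of $\log N$.

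*Proof.* See Appendix H. ∎

### A. Comparison with Related Works

| Method | Rounds | Messages |
|---|---|---|
| Primal-dual splitting [1], [2] | $O(1/\varepsilon)$ | vectors of local size |
| Path-following [7], with one global solve per iteration | $O(D\sqrt N\,L)$ | polynomial length |
| NDS (Theorem 1) | $\tilde O(D^{1/2+\delta}\sqrt N\,L)$ | polynomial length |
| Any protocol (Theorem 2) | $\tilde\Omega(\min\{1/\varepsilon,\sqrt{ND}\}^{1-\delta})$ | any polynomial length |

The constant for [1] also depends on the problem data and on the weight matrices. The table shows that the exponent in the rate $O(1/k)$ cannot be improved in the worst case for $k$ below $\sqrt{ND}$. Beyond about $D^\delta\sqrt{ND}$ rounds, NDS converges linearly, apart from logarithmic factors.

## V. Conclusion

With messages of polynomial length and inverse-polynomial accuracy, the round complexity of convex optimization with neighbor coupling is $\min\{1/\varepsilon,\sqrt{ND}\}$, up to an arbitrarily small loss in the exponent and logarithmic factors. Three questions remain open: whether $D^\delta$ can be replaced by logarithmic factors, what is possible with short messages, and what the optimal bound is on each individual network.

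## Appendix

We use the following fact. If $R$ is nonexpansive and $\tilde R=R-b-M\xi$, then
$$
\mathbb E(R-b)(R-b)^T\preceq I,\qquad \mathbb E\tilde R\tilde R^T\preceq\tfrac12I. \tag{7}
$$
Indeed, for a unit vector $w$, the Hermite components $\phi_j$ of the $1$-Lipschitz function $\phi=\langle w,R\rangle$ satisfy $\sum_jj\,\mathbb E\phi_j^2=\mathbb E\|\nabla\phi\|^2\le1$.

### A. Proofs of Propositions 1 and 2

To pass from level $k-1$ to level $k<H$, contract the current clusters and weight the edges by their dimensions. Grow a ball in the remaining graph until the weight leaving it is at most $1/\beta$ times the weight inside it. Remove the ball and repeat.

After the first expansion the inside weight is at least $1$. Each further expansion multiplies it by at least $1+1/\beta$, so the radius is at most $1+2\beta\ln N$. The cut edges are charged to disjoint sets of inside edges, so the cut weight falls by a factor of at least $\beta$. Induction gives the claims for $k<H$, and $D=\beta^H$ gives them for $k=H$.

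For Proposition 2, convexity, the Lipschitz bound and the projection property follow directly from (2). Evaluating $f$ at the common edge values of $x^\star$ gives $\min f\le h^\star$.

Given $y$, let $x$ consist of the minimizers in (2), and put $s=\sum_i\|x_i-y_i\|$. Then
$$f(y)=h(x)+2s,\qquad \|Ax\|\le s,\qquad h(x)\ge h^\star-\|Ax\|.$$
Hence $f(y)\ge h^\star+s$, and the remaining claims follow. ∎

### B. Proof of Lemma 1

Let $p(\xi)$ be the point (3). Since $b=0$,
$$-\eta\le\mathbb EQ(p(\xi)-p')=Q(z-p')+\sigma^2(m-\mathbb E\|R\|^2).$$
This is the first claim.

Replacing $F$ by $F\operatorname{diag}(U,V)$, with $U$ and $V$ orthogonal, preserves matching. By the hyperbolic CS decomposition [21], such replacements in $F$ and $F'$ let us assume that $F'=F\mathsf B(S)$ with $S$ diagonal. Let $c_j=(1+S_{jj}^2)^{1/2}\ge1$.

Use the same $\xi$ in both charts. Since $b,b',M,M'$ all vanish, expanding $Q$ gives
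$$
\mathbb EQ(p(\xi)-p'(\xi))=Q(z-z')+m(\sigma-\sigma')^2-\mathbb E\|\sigma R-\sigma'R'\|^2-2\sigma\sigma'\sum_j(c_j-1)(1-\mathbb ER_jR_j').
$$
By (7), $\mathbb ER_jR_j'\le1/2$, so the last two terms are nonpositive. The left side is at least $-\eta$. ∎

### C. Proof of Lemma 2

Let $R',b',M',\tilde R'$ refer to the new chart, and put $e=\|(b,M)\|$ and $e'=\|(b',M')\|$. Writing the new point (3) in the old coordinates gives
$$
C_2R'(\xi)=\big[R(\xi)-\hat b-S\xi\big]+\big[R(\xi+d)-R(\xi)\big],\qquad d=a+(C_1-I)\xi+S^TR'(\xi). \tag{8}
$$
Decompose $d=a+S^T\tilde R'+d_2$. By (7) and $\|C_1-I\|\le\|S\|^2/2$,
$$
\|S^T\tilde R'\|_{L^2}\le\|S\|/\sqrt2,\qquad \|d_2\|_{L^2}\le\|S\|(\|S\|+e').
$$

Project (8) onto the Hermite degrees $0$ and $1$. The first bracket contributes a term of norm $\zeta$. The second has $L^2$ norm at most $\|d\|_{L^2}$. Since $C_2\succeq I$ and $\tilde R'$ has mean zero,
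$$
e'\le\zeta+\big(\|a\|^2+\tfrac12\|S\|^2\big)^{1/2}+\|S\|(\|S\|+e'). \tag{9}
$$

Next, let $\psi(t)=\mathbb ER(\xi+ta)$. Gaussian integration by parts gives
$$\psi'(0)=Ma,\qquad \psi''(t)=\mathbb E[\partial_aR(\xi+ta)\langle a,\xi\rangle],$$
so $\|\psi''\|\le\|a\|^2$. Take expectations in (8) and compare $R(\xi+d)$ with $R(\xi+a)$. This yields
$$
\|b'\|\le\zeta+\|Ma\|+\tfrac12\|a\|^2+\|S\|/\sqrt2+\|S\|(\|S\|+e'). \tag{10}
$$

By (5), $\|a\|\le\|b\|+\zeta+\|u\|$. Also, $\|S\|\le\|M\|+\zeta$. For small $c_0$, (9) first gives $e'=O(e+\zeta+\|u\|)$. Then, with an error term $E=O(\zeta+\|u\|+e^2)$, (9) and (10) become
$$
e'\le\big(\|b\|^2+\tfrac12\|M\|^2\big)^{1/2}+E,\qquad \|b'\|\le\|M\|/\sqrt2+E .
$$
Since $\Phi'^2=e'^2+\frac12\|b'\|^2$,
$$
\Phi'\le\big(\|b\|^2+\tfrac34\|M\|^2\big)^{1/2}+2E\le\sqrt{3/4}\;\Phi+2E .
$$
As $\sqrt{3/4}<0.9$ and $e\le\Phi$, a sufficiently small $c_0$ proves the lemma. ∎

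### D. Proof of Lemma 3

We use induction on $k$. At level $0$, the relations are maximal monotone and do not depend on $\tau$. A difference between a point of $\mathcal A_{i,\tau}$ and a point of $\mathcal L_i$ has the form $(y,\lambda y+g)$ with $\|g\|\le2$. Its $Q$-value is at least $-1/\lambda$. This proves (a) at level $0$.

Now let $k\ge1$ and $\sigma=\sigma_{k-1}$.

*The inequalities in (a).* Apply Lemma 1 to the product of the children of the given clusters. A product of matched charts is matched, and the dimension is at most $m_{k-1}$. We have $m_{k-1}(\sigma-\sigma')^2=(\tau-\tau')^2$, and the wiring preserves $Q$. This gives the first inequality.

For the graph of $P\succ0$, every chart with center on the graph and frame $F_P$ has $R\equiv0$, so it is matched at every scale. Lemma 1 with $\sigma'=\sigma$ gives the second inequality. Taking $\tau'=\tau$ in the first shows that $\mathcal A_{K,\tau}$ is monotone.

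*Part (b).* Compare the points (3) for $\tau$ and $\tau'$, in the same chart and with the same $\xi$. By (a) for the children,
$$
\mathbb E\|\sigma R-\sigma'R'\|^2\le(\sigma-\sigma')^2\,\mathbb E\|\xi\|^2+(k-1)(\tau-\tau')^2\le k(\tau-\tau')^2 .
$$
Hence $\sigma'\Phi'\le\sigma\Phi+\sqrt{3k/2}\,(\tau-\tau')$. The claim follows from $\sigma'\ge\sigma/2$ and $\sigma/\sigma'-1\le2(\tau-\tau')/\sigma$.

*Part (c).* In the initial chart, $z+\sigma F(\xi,0)$ belongs to the product of the $\mathcal L_{K'}$. Comparing this point with (3) gives $\sigma^2\|R(\xi)\|^2\le n/\lambda$.

*Part (d).* Repeat exact steps with $u=0$. By Lemma 2, the residuals are at most $0.9^j\Phi$. The increments $a,\hat b,S,v$ are therefore summable, and the states converge. The moments $(b,M)$ depend continuously on the chart, so the limiting chart is matched. The limiting $p$ thus belongs to $\mathcal A_{K,\tau}$ and lies on the load. By (5), its reading has moved by at most $\sigma\sum_j0.9^j\Phi=10\sigma\Phi$.

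*Maximality.* Given any load, take the initial state at the parameter $\max\{\tau,\tau_0\}$. By (c), its residual is at most $c_0$. Alternate exact steps with sufficiently small decreases of the parameter until it equals $\tau$. Lemma 2 and (b) keep the residual at most $c_0$. The construction in (d) then produces a point of $\mathcal A_{K,\tau}$ on the load. ∎

### E. Proof of Lemma 4

Constants in this proof may depend on $H$, and $\Gamma_0$ is taken large enough for all comparisons.

A run makes $O(L)$ calls at its top level. A call at level $j$ has at most $4\kappa^2\sqrt{m_{j-1}/m_j}$ iterations. Hence a level-$k$ tracker performs at most
$$
O(L)\prod_{j=k}^{\bar k}4\kappa^2\sqrt{m_{j-1}/m_j}\;\le\;O(L)\,(4\kappa^2)^H\sqrt{m_{k-1}}\;\le\;\Gamma^2 \tag{11}
$$
iterations.

*A good event for the seeds.* Choose the $J_k$ from the top level downward, and condition on the seeds of levels above $k$. The state of a level-$k$ tracker is determined by:

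- its cluster and the indices of the replicas above it;
- the iteration number;
- the rounded averages produced so far by it and by the trackers above it.

By (11), there are at most $\exp(\Gamma^{C_1})$ possible pairs of consecutive states. The constant $C_1$ does not depend on $J_k$, and the list of possibilities does not depend on the level-$k$ seeds.

Write $\hat\zeta=\zeta_k/\Gamma$ and $m=\dim\xi\le m_{k-1}$. Consider a possible transition from a state with $\Phi\le c_0$, for which $\|S\|\le1$ and $\tau-\tau'\le\sigma$. Define
$$
g(\xi)=\|(C_1-I)\xi\|+\|S^TR(\xi)\|+(1-\sigma'/\sigma)\|\xi\|.
$$
We have $(1-\sigma'/\sigma)\sqrt m\le1$. Together with (7), this shows that $g$ is $3$-Lipschitz with mean at most $4$. Gaussian concentration gives
$$\Pr(g>\kappa/2)\le e^{-\kappa^2/100},$$
which is smaller than any fixed negative power of $\Gamma$.

When $\Phi\le c_0$, each coordinate of $R$ is $1$-Lipschitz with mean of absolute value at most $1$. The entries of $R(\xi)$ and $R(\xi)\xi^T$ are therefore subexponential with absolute constants.

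Take $J_k$ to be a sufficiently large fixed power of $\Gamma$. The Bernstein and Hoeffding inequalities [22], Gaussian concentration and a union bound show that the following all hold, except with probability $1/(10H^2)$:

- (E1) For every possible state with $\Phi\le c_0$, the seed averages of $R(\xi_j)$ and $R(\xi_j)\xi_j^T$ are jointly within $\hat\zeta/4$ of $(b,M)$.
- (E2) For every transition as above, at most a fraction $\hat\zeta\Gamma^{-5}$ of the seeds have $g(\xi_j)>\kappa/2$.
- (E3) Every seed satisfies $\|\xi_j\|\le\sqrt m+\kappa$.

Assume these events at all levels. The rest of the argument is deterministic, by induction on $k$. Level $0$ is exact.

*The invariant.* We show, iteration by iteration, that $\Phi\le c_0$ and that a replica with index $j$ is discarded only in a transition with $g(\xi_j)>\kappa/2$. Initially $\Phi\le\min\{c_0,\zeta_k/10\}$, by Lemma 3(c) and the choice of $\tau_0$. Lemma 3(d) then gives the required accuracy of the initial point.

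Suppose the invariant holds so far. Since $F$ is block diagonal, so is $M$. The error in $(\hat b,S)$ has four sources:

1. Sampling contributes at most $\hat\zeta/4$, by (E1).
2. The errors of the surviving replicas contribute at most $\sqrt n\,\zeta_{k-1}(1+\sqrt m+\kappa)\le\hat\zeta/4$.
3. By (E2) and (11), the indices with a discarded replica form a fraction at most $\hat\zeta\Gamma^{-3}$. By (E3), each has $\|R(\xi_j)\|(1+\|\xi_j\|)\le\Gamma^2$. They contribute at most $\hat\zeta/4$.
4. Rounding contributes at most $\hat\zeta/4$. Clipping cannot increase the error.

The total error is thus at most $\hat\zeta$.

Admissibility and the choice of $I_k$ give $\|u\|\le2/\kappa$ and $(\tau-\tau')/\sigma\le2/\kappa$ in each iteration. Lemma 2 and Lemma 3(b) give
$$\Phi'\le0.9c_0+O(\hat\zeta+1/\kappa)\le c_0.$$
The decrease of $\tau$ is also admissible for the replicas.

It remains to bound their offsets. The previous answers are the blocks of $z+\sigma F(\xi_j,r_j)$. Since $\mathsf B(S)^{-1}=\mathsf B(-S)$, their offsets from the new loads (6) are the blocks of
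$$
\sigma\big[C_1(\xi_j-a)-S^T(r_j-\hat b)\big]-\sigma'\xi_j .
$$
For a surviving replica, its block has norm at most $\sigma(g(\xi_j)+O(1))$. This is at most $\kappa\sigma$ whenever $g(\xi_j)\le\kappa/2$. The invariant is preserved.

*Accuracy.* After the first $I_k$ iterations of a call, $p$ is on the new load and $\tau$ has its requested value. After the remaining $\kappa^2$ iterations,
$$
\Phi\le0.9^{\kappa^2}+10C_0\hat\zeta\le\zeta_k/10 .
$$
Lemma 3(d) and $\sigma_{k-1}\le\sigma_k$ complete the induction. ∎

### F. Proof of Theorem 1

*Correctness.* Assume the event of Lemma 4 for all $\bar k$. This has probability at least $9/10$.

Consider a run on $\bar K$. Its top-level calls are admissible, since the load never changes and $\sigma_{\bar k}=\tau$. Let $y^\lambda$ minimize, over the edges inside $\bar K$,
$$
\sum_{i\in\bar K}\Big(f_i(y_i)+\frac\lambda2\|y_i\|^2\Big)+\frac\lambda2\|y_{\rm port}\|^2 .
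$$
The quadratic terms involve only variables that are not yet fixed. The optimality conditions give a point $p^\star\in\mathcal A_{\bar K,0}$ on the load $\theta=-\lambda y$, with $y$-component $y^\lambda_{\rm port}$.

Let $p=(y,\theta)$ be the point of $\mathcal A_{\bar K,\tau}$ on the same load. By Lemma 3(a),
$$
\lambda\|y-y^\lambda_{\rm port}\|^2=-Q(p-p^\star)\le H\tau^2 .
$$
By Lemma 4, the returned $y$-component is within $\tau/\sqrt\lambda$ of $y$.

By Proposition 2, the unregularized subproblem has a minimizer whose blocks lie in unit balls. Regularization therefore costs at most $3\lambda/2$ per edge of $\bar K$. Moreover, $f$ is $4\sqrt N$-Lipschitz. All runs of one level together thus raise the optimal value by at most
$$
\tfrac32\lambda N+4n\sqrt N\,(1+\sqrt H)\,\tau_{\rm end}/\sqrt\lambda\;\le\;\varepsilon/H .
$$
After the runs of level $1$, every edge is fixed and $f(y)\le h^\star+\varepsilon$. Proposition 2 gives an $\varepsilon$-solution.

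*Complexity.* Trackers of the same level move in lockstep, and flooding at level $k$ takes $\rho_k$ rounds. By (11), the runs of one level take at most
$$
O(L)(4\kappa^2)^H\sum_{k=1}^H\rho_k\sqrt{m_{k-1}}\;\le\;\tilde O(L)\sum_{k=1}^H\beta^k\sqrt{N/\beta^{k-1}}\;=\;\tilde O\big(L\sqrt N\,D^{1/2+1/(2H)}\big)
$$
rounds. There are $H$ levels of runs.

The number of trackers is polynomial in $\Gamma$. In each iteration, a tracker floods $O(N^2)$ numbers of $O(\log\Gamma)$ bits each. This proves the bound on the message length. ∎

### G. Proof of Theorem 2

We encode a long pointer chain in a convex feasibility problem. A direct chain would amplify errors exponentially. Routing each part of the chain by a Reed–Solomon code prevents this. Notation is local to this appendix.

*Parameters.* Let
$$r_0=10\lceil\log_2(2NB)\rceil,\qquad \Sigma=\{0,1\}^{r_0},\qquad r=r_0(\lfloor\log_2N\rfloor+1).$$
Let $\gamma$ be the least power of two that is at least $16r$, and set
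$$
q=\gamma^{\lceil1/\delta\rceil},\qquad \Lambda=q/\gamma\ge q^{1-\delta},\qquad \nu=r/q\le\frac1{16\Lambda},\qquad \alpha=1+\frac1{2\Lambda}.
$$
Then $q$ is polylogarithmic in $2NB$. If $W<q^5$, the claim is vacuous for large $C$.

Otherwise, let $\ell=\min\{\lfloor D/4\rfloor,\lfloor W/q^5\rfloor\}$. Let $t\ge1$ be the largest integer with $q^{t+4}\ell\le W$, and put $T=\Lambda^t$.

A *key* is a tuple $c\in\Sigma^j$ with $j\le t+1$. Read its bits as the coefficients of a polynomial $c(\cdot)$ of degree less than $r$ over $\mathbb F_q$. Let $v(c)\in\{0,1\}^{q\times q}$ be the indicator of its graph, and define
$$
s_c(w)=\frac1q\sum_{a}\sum_{b\ne c(a)}w_{ab}.
$$
This functional has norm at most $1$. It satisfies $s_c(v(c))=0$, and $s_c(v(c'))\in[1-\nu,1]$ for every other key $c'$ of the same length. For $\pi:\Sigma\to\Sigma$, let $\pi(c)$ denote $c$ with $\pi$ applied to its last entry.

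*Modules.* A module for $\pi$ with key length $j$ is a rooted tree of agents, each owning a convex cone. Its root has an upper variable $(u,w)\in\mathbb R^{q^2}\times\mathbb R^{q^2}$.

A module of depth $0$ is a single agent. Its cone is generated by the pairs $(v(c),v(\pi(c)))$ for $c\in\Sigma^j$.

A module of larger depth represents a composition $\pi=\pi^{\Lambda}\circ\dots\circ\pi^{1}$. Partition $\mathbb F_q$ into sets $A_1,\dots,A_\Lambda$ of size $\gamma$. For every $(a,b)\in A_i\times\mathbb F_q$, attach to the root a module for $\pi^i$, with depth one less and key length $j+1$.

The root's cone has one generator for each $(c,p_1,\dots,p_\Lambda)\in\Sigma^j\times\Sigma^\Lambda$. Let $p_0$ be the last entry of $c$, and let $c'$ be $c$ with that entry replaced by $p_\Lambda$. The generator has the following components:

- Its upper variable is $(v(c),v(c'))$.
- On the edge to child $(a,b)$ with $a\in A_i$, it equals $(v(c,p_{i-1}),v(c,p_i))$ if $b=c(a)$, and zero otherwise.

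This cone does not depend on $\pi$. Finally, replace each edge leading to a depth-$0$ module by a path of $\ell$ edges. Each inner agent of the path requires its two variables to be equal.

Given a key $c$, put $p_0^\star=p_0$ and $p_i^\star=\pi^i(p^\star_{i-1})$. The *active* edges are those leading to the children $(a,c(a))$, together with the active edges of these children for the keys $(c,p^\star_{i-1})$.

Choose the corresponding generators recursively, and assign zero elsewhere. This gives a point of all the cones with no mismatch on any edge. Its upper variable is $(v(c),v(\pi(c)))$, and all its other nonzero variables lie on active edges.

**Claim.** For every key $c$ and every assignment $x$ in the cones,
$$
s_{\pi(c)}(w)\le\alpha\,s_c(u)+2\sum_{e\text{ active}}\|(Ax)_e\|. \tag{12}
$$

To prove this, write the root's variable as a nonnegative combination of generators. Let $\eta$ be the total weight of those whose key differs from $c$. Then $\eta\le s_c(u)/(1-\nu)$. At depth $0$ we have $s_{\pi(c)}(w)\le\eta$, which proves (12).

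At larger depth, introduce three quantities:

- $\omega_i$ is the weight of the generators with key $c$ and $p_i\ne p_i^\star$. Thus $\omega_0=0$.
- $\eta_a$ is the weight of the generators whose key differs from $c$ but takes the value $c(a)$ at $a$. Thus $\sum_a\eta_a\le r\eta$.
- $E_a$ is the sum of $\|(Ax)_e\|$ over the active edges leading to or inside child $(a,c(a))$.

The child's keys contain the parent's key as a prefix. The generators counted by $\eta_a$ are therefore wrong at both the input and the output of that child. For $a\in A_i$, the induction hypothesis and $\sqrt{1+\alpha^2}\le2$ give
$$
(1-\nu)(\omega_i+\eta_a)\le\alpha(\omega_{i-1}+\eta_a)+2E_a .
$$
Average over $a\in A_i$ and use $\alpha/(1-\nu)\le1+1/\Lambda$. This gives
$$
\omega_i\le\Big(1+\frac1\Lambda\Big)\omega_{i-1}+\frac1\gamma\sum_{a\in A_i}\Big(\frac{\eta_a}\Lambda+3E_a\Big).
$$
Since $(1+1/\Lambda)^\Lambda<3$ and $\gamma\ge16r$, we obtain
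$$\omega_\Lambda\le\frac{3\eta}{16\Lambda}+\sum_aE_a.$$
Finally, $s_{\pi(c)}(w)\le\eta+\omega_\Lambda$ and $(1+\frac3{16\Lambda})/(1-\nu)\le\alpha$. This proves (12).

*The instance.* Take the depth-$t$ module with key length $1$ for $\pi_T\circ\dots\circ\pi_1$. Each depth-$0$ agent, which we call a leaf, knows one table $\pi_j$. Above the root, attach an output agent with the set
$$\{v(0)\}\times\operatorname{conv}\{v(p):p\in\Sigma\}.$$
The diameter is at most $2(t+\ell)\le D$, and the local dimensions are $O(q^4)$.

The total dimension is at most $4q^{2t+2}\ell$. If $\ell=\lfloor D/4\rfloor$, this is at most $4W^2/(q^6\ell)\le N$. Otherwise $t=1$, and it is at most $4W/q\le N$.

There are at most $E=2q^t\ell$ active edges, counting the top edge. Let $X_i$ be the set of agent $i$. Put
$$\varrho=2\sqrt{qE},\qquad h_i=\operatorname{dist}(\cdot,X_i/\varrho).$$
The feasible point constructed above has norm at most $\varrho$. Hence Assumption 1 holds with $h^\star=0$ and $w^\star=0$.

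Given an $\varepsilon$-solution $x$, let $x_i'$ be the projection of $\varrho x_i$ onto $X_i$. Then $\|Ax'\|\le2\varepsilon\varrho$, so the active mismatches sum to at most
$$2\varepsilon\varrho\sqrt E\le8q^{-7/2}.$$
Let $p_0=0$ and $p_j=\pi_j(p_{j-1})$. By (12), the output agent's vector $w'$ satisfies $s_{p_T}(w')\le1/8$.

For $p\ne p_T$, we have $s_p+s_{p_T}\ge1-\nu$ on the convex hull of the code vectors. The output agent's actual vector $w$ satisfies $\|\varrho w-w'\|\le\varepsilon\varrho\le1/8$. It follows that $p_T$ is the unique minimizer of $p\mapsto s_p(\varrho w)$. Thus an $\varepsilon$-solution reveals $p_T$.

*Pointer chasing.* Choose the tables independently and uniformly, and fix the protocol's randomness. Suppose it uses at most $(T-1)\ell$ rounds. Split these into $T-1$ phases of length $\ell$.

Only the leaves have private data, and distinct leaves are at distance at least $2\ell$. The messages a leaf sends in one phase are therefore determined by its table and by the messages of all leaves in earlier phases. The output is determined by the leaves' messages. These have entropy at most $2N^2B$.

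Let $Y_k$ consist of the leaves' messages in the first $k$ phases, together with $p_1,\dots,p_k$. Conditionally on $Y_k$, the tables are independent. Let $\Delta_k$ be the expected total variation distance from uniform of $p_{k+1}$ given $Y_k$. Then $\Delta_0=0$.

Let $U$ denote the phase-$k$ messages of the leaves holding $\pi_{k+1}$. Given $Y_{k-1}$, the pointer $p_k$ is independent of $(\pi_{k+1},U)$. The law of $\pi_{k+1}$ given $Y_k$ is its law given $(Y_{k-1},U)$.

Replacing $p_k$ by a uniform index therefore costs at most $\Delta_{k-1}$. The entries of $\pi_{k+1}$ are independent a priori, so superadditivity of mutual information and Pinsker's inequality give
$$
\Delta_k\le\Delta_{k-1}+\sqrt{(2N^2B+Tr_0)/|\Sigma|}.
$$
Since $T\le N$ and $|\Sigma|\ge(2NB)^{10}$, the probability of determining $p_T$ is at most $|\Sigma|^{-1}+\Delta_{T-1}<1/2$.

A successful protocol therefore needs more than
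$$
(T-1)\ell\;\ge\;\tfrac12(q^t\ell)^{1-\delta}\;\ge\;W^{1-\delta}/(2q^5)
$$
rounds. ∎

### H. Proof of Corollary 1

Theorem 2 gives the lower bound. If $W=\sqrt{ND}$, Theorem 1 and $D\le W$ give the upper bound. It remains to recall the $O(1/\varepsilon)$ bound in our model.

Apply the method of [2], with both step sizes equal to $1/2$, to minimizing $\sum_if_i(x_i)$ subject to $Ax=0$. Here $A$ has operator norm $\sqrt2$. The pair $(x^\star,w^\star)$ remains a saddle point, because $\|(A^Tw^\star)_i\|\le1$.

By [2, Theorem 1], the average $\bar x$ of $k$ iterates satisfies
$$
\sum_if_i(\bar x_i)-h^\star+2\|A\bar x\|=O(1/k).
$$
Combining this with $\sum_if_i(\bar x_i)\ge h^\star-\|A\bar x\|$ gives $O(1/k)$ bounds on both errors. The argument of Appendix A transfers these bounds to the minimizers in (2).

Each iteration takes one round. The iteration is nonexpansive in a norm equivalent to the Euclidean norm [23], and the $f_i$ are Lipschitz. Hence $O(L)$ bits per transmitted number suffice. ∎

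## References

[1] X. Wu, H. Wang, and J. Lu, "Distributed optimization with coupling constraints," arXiv:2102.12989, 2021.

[2] A. Chambolle and T. Pock, "A first-order primal-dual algorithm for convex problems with applications to imaging," *J. Math. Imaging Vision*, vol. 40, 2011.

[3] L. Ran, H. Li, L. Zheng, J. Li, and R. Tang, "Distributed optimization involving non-Lipschitzian, linear composite functions: Unified algorithm design and convergence analysis," arXiv:2611.07703, 2026.

[4] Y.-U. Kim and H.-S. Ahn, "Distributed optimization with coupled constraints over time-varying digraph," arXiv:2604.10422, 2026.

[5] D. Yarmoshik, A. Rogozin, N. Kiselev, D. Dorin, A. Gasnikov, and D. Kovalev, "Decentralized optimization with coupled constraints," arXiv:2407.02020, 2024.

[6] D. Yarmoshik, N. T. Nguyen, A. Rogozin, and A. Gasnikov, "Decentralized optimization with mixed affine constraints," arXiv:2602.04479, 2026.

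[7] Y. Nesterov and A. Nemirovskii, *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM, 1994.

[8] S. Khoshfetrat Pakazad, A. Hansson, and M. S. Andersen, "Distributed primal-dual interior-point methods for solving loosely coupled problems using message passing," arXiv:1502.06384, 2015.

[9] T. de Vos, "Minimum cost flow in the CONGEST model," arXiv:2304.01600, 2023.

[10] J. Zhang and P. Jaillet, "Multi-timescale primal dual hybrid gradient with application to distributed optimization," arXiv:2506.15387, 2025.

[11] B. Nguyen, S. Wei, and T. X. Nghiem, "Communication-efficient ADMM over hierarchical networks," arXiv:2609.09361, 2026.

[12] Y. Arjevani and O. Shamir, "Communication complexity of distributed convex learning and optimization," in *Proc. NeurIPS*, 2015.

[13] S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, and A. Sidford, "Complexity of highly parallel non-smooth convex optimization," in *Proc. NeurIPS*, 2019.

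[14] G. J. Minty, "Monotone (nonlinear) operators in Hilbert space," *Duke Math. J.*, vol. 29, 1962.

[15] J. C. Duchi, P. L. Bartlett, and M. J. Wainwright, "Randomized smoothing for stochastic optimization," *SIAM J. Optim.*, vol. 22, 2012.

[16] S. Bartz, H. H. Bauschke, S. M. Moffat, and X. Wang, "The resolvent average of monotone operators: Dominant and recessive properties," *SIAM J. Optim.*, vol. 26, 2016.

[17] S. Rangan, P. Schniter, and A. K. Fletcher, "Vector approximate message passing," *IEEE Trans. Inf. Theory*, vol. 65, 2019.

[18] A. Manoel, F. Krzakala, G. Varoquaux, B. Thirion, and L. Zdeborová, "Approximate message-passing for convex optimization with non-separable penalties," arXiv:1809.06304, 2018.

[19] N. Alon, R. M. Karp, D. Peleg, and D. West, "A graph-theoretic game and its application to the k-server problem," *SIAM J. Comput.*, vol. 24, 1995.

[20] N. Nisan and A. Wigderson, "Rounds in communication complexity revisited," *SIAM J. Comput.*, vol. 22, 1993.

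[21] N. J. Higham, "J-orthogonal matrices: Properties and generation," *SIAM Rev.*, vol. 45, 2003.

[22] R. Vershynin, *High-Dimensional Probability*. Cambridge University Press, 2018.

[23] B. He and X. Yuan, "Convergence analysis of primal-dual algorithms for a saddle-point problem: From contraction perspective," *SIAM J. Imaging Sci.*, vol. 5, 2012.
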